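\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\seq{\subseteq}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\Stab{\operatorname{Stab}}
\def\Bohr{\operatorname{Bohr}}
\def\Spec{\operatorname{Spec}}
\newcommand{\claim}{\hfill$\dashv_{\text{\scriptsize{claim}}}$}

\title[A quadratic Bogolyubov theorem]{A quadratic Bogolyubov theorem for arbitrary finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if $A$ has density $\alpha$ in a finite abelian group, then $4A-4A$ contains a Bohr set of rank $O(\log^2(2/\alpha))$ and radius $\Omega(\log^{-2}(2/\alpha))$. This solves a problem of Schoen, with eight summands in place of six. A quadratic bound was known only for groups of bounded exponent, and the best general bound was cubic. We deduce a quadratic Bogolyubov--Ruzsa theorem in the integers. We also prove that a subset of $\{1,\ldots,N\}$ with no nontrivial solution to a given invariant equation has density at most $\exp(-(\log N)^{1/3-o(1)})$, where $o(1)$ tends to $0$ as $N$ and the number of variables grow. The proofs use stabilizers of convolutions, and a sampling argument in which the samples are translated at exponentially different speeds.
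\end{abstract}

\maketitle

\section{Introduction}

In \cite{Con}, Conant proved that a stable subset of a finite group is close to a union of cosets of a subgroup of polynomial index. He also proved a Bogolyubov--Ruzsa theorem with polynomial bounds for stable sets of small tripling, and Conant and Terry \cite{CT} later obtained such a theorem for sets of bounded VC-dimension. These results depend on the fact that a set of bounded VC-dimension has a large stabilizer, that is, it is almost fixed by many translations. The problem behind them is to find the right bounds for sets with no tameness assumption. Here we consider that problem in abelian groups, where it goes back to Bogolyubov \cite{Bog} and Ruzsa \cite{Ruz}.

A general abelian group may have few subgroups, so one works with Bohr sets. Given a finite abelian group $G$, a set $\Gamma$ of characters, and $\rho>0$, the set
\[
\Bohr(\Gamma,\rho)=\{x\in G:|\gamma(x)-1|\leq\rho\text{ for all }\gamma\in\Gamma\}
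\]
is a \textbf{Bohr set} of \textbf{rank} $|\Gamma|$ and \textbf{radius} $\rho$. Bogolyubov's Lemma says that if $A\seq G$ has density $\alpha$, then $2A-2A$ contains a Bohr set whose rank and radius depend only on $\alpha$. The \emph{polynomial Bogolyubov conjecture} asks for rank $O(\log(2/\alpha))$, where any fixed number of summands is allowed. It is open even in $\F_2^n$, despite the proof of Marton's conjecture \cite{GGMT}. Sanders \cite{SanBR} obtained rank $O(\log^4(2/\alpha))$ using the sampling method of Croot and Sisask \cite{CS}, and Ko\'sciuszko \cite{Kos} brought the exponent arbitrarily close to $3$ by using more summands. The best general result is very recent.

\begin{theorem}[Fei \cite{Fei}; Hosseini, Kelley, Lovett \cite{HKL}]\label{thm:cubic}
If $G$ is a finite abelian group and $A\seq G$ has density $\alpha>0$, then $2A-2A$ contains a Bohr set of rank $O(\log^3(2/\alpha))$ and radius $\Omega(\log^{-3}(2/\alpha))$.
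\end{theorem}

Schoen hoped to find a Bohr set of rank $O(\log^2(2/\alpha))$ and radius $\Omega(\log^{-2}(2/\alpha))$ inside $3A-3A$. His problem is recorded as open in \cite[Section 1.1]{PRS}, with the comment that in applications any absolute bound on the number of summands would serve. So far, quadratic bounds have required bounded torsion.

\begin{theorem}[Polcyn, Reiher, Schoen \cite{PRS}; Hosseini, Kelley, Lovett \cite{HKL}]\label{thm:torsion}
Suppose $G$ is a finite abelian group and $A\seq G$ has density $\alpha>0$.
\begin{enumerate}[$(a)$]
\item If $G$ has exponent $q$, then $(2q+2)A-(2q+2)A$ contains a subgroup of index $\exp(O_q(\log^2(2/\alpha)))$.
\item If $G=\F_p^n$, then $4A-4A$ contains a subspace of codimension $O(p\log^2(2/\alpha))$.
\end{enumerate}
\end{theorem}

Both proofs use the identity $qx=0$ to cancel an error term, and neither says anything about $\Z/N\Z$ for large $N$. This leaves three questions.

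\begin{enumerate}
\item Is there a quadratic bound in every finite abelian group?
\item Can the dependence on $p$ be removed from Theorem \ref{thm:torsion}$(b)$?
\item Is there a quadratic Bogolyubov--Ruzsa theorem for sets of integers?
\end{enumerate}

We answer all three positively.

\begin{theorem}[main result]\label{thm:main}
Suppose $G$ is a finite abelian group and $A\seq G$ has density $\alpha>0$. Then $4A-4A$ contains a Bohr set of rank $O(\log^2(2/\alpha))$ and radius $\Omega(\log^{-2}(2/\alpha))$. Moreover, each element of this Bohr set has at least $\frac14\alpha^8|G|^7$ representations as $a_1+\dots+a_4-a_5-\dots-a_8$ with $a_i\in A$.
\end{theorem}

The implied constants are absolute. A Bohr set of rank $d$ in $\F_p^n$ contains a subspace of codimension at most $d$, so Theorem \ref{thm:main} answers questions $(1)$ and $(2)$. It does not prove the polynomial Bogolyubov conjecture, and it uses two more summands than Schoen asked for.

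As in \cite{Con}, the structured set is found inside a stabilizer. A general set need not have a large stabilizer, but a fourfold convolution does. Let $\mu_A$ be the uniform probability measure on $A$. Given a probability measure $f$ on $G$, set $\tau_tf(x)=f(x-t)$ and
\[
\Stab_\epsilon(f)=\{t\in G:\|\tau_tf-f\|_1\leq\epsilon\}.
\]

\begin{theorem}\label{thm:stab}
Suppose $G$ is a finite abelian group and $A_0,A_1,A_2,A_3\seq G$ have density at least $\alpha>0$. Then for any $0<\epsilon\leq 1$, the set $\Stab_\epsilon(\mu_{A_0}*\mu_{A_1}*\mu_{A_2}*\mu_{A_3})$ contains a Bohr set of rank $O(\epsilon^{-2}\log^2(2/\alpha))$ and radius $\Omega(\epsilon^3\log^{-2}(2/\alpha))$.
\end{theorem}

The outline of the proof is taken from \cite{HKL}, where the case $G=\F_2^n$ is proved. Following Lee \cite{Lee}, one replaces $\mu_{A_0}$ by a measure proportional to $e^h$, where $h$ is a threefold convolution of a function of size $\lambda=O(\log(2/\alpha))$. One then estimates $h$ from random samples of the other three sets. The estimator must be \emph{covariant}: a suitable translation of the samples must translate the estimate by $t$. An ordinary average of $r$ samples has error about $\lambda/\sqrt r$, which leads to the cubic bound. In \cite{HKL} a cubic polynomial in three such averages is used to cancel the linear part of the error, leaving $\lambda/r$. That estimator is covariant because $3t=t$.

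Our contribution is an estimator with error $O(\lambda/r)$ that is covariant in every abelian group (Lemma \ref{lem:tech}). We use about $\log r$ groups of samples, and the $i$th group is translated by $2^it$. Comparing consecutive groups moves the linear error from one group to the next and halves it, so that at the end it is negligible. The later groups can be geometrically smaller, and so the total number of samples is still $O(r)$. The device is reminiscent of Marchaud's inequality for moduli of smoothness and of Kitaev's phase estimation.

Theorem \ref{thm:main} transfers to the integers in the usual way, which answers question $(3)$. The same transfer applied to Theorem \ref{thm:cubic} gives exponent $3$.

\begin{corollary}\label{cor:Z}
Suppose $A\seq\Z$ is finite and nonempty with $|A+A|\leq K|A|$, where $K\geq 3$. Then $4A-4A$ contains a proper generalized arithmetic progression of rank $O(\log^2K)$ and size at least $\exp(-O(\log^2K\log\log K))|A|$.
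\end{corollary}

Our method also works inside a Bohr set, and this gives new bounds of Roth type. An equation $a_1x_1+\dots+a_sx_s=0$, with nonzero integer coefficients, is \textbf{invariant} if $a_1+\dots+a_s=0$. A solution is \textbf{trivial} if $x_1=\dots=x_s$.

\begin{theorem}\label{thm:roth}
Fix $k\geq 1$ and an invariant equation in $s\geq \frac23(4^{k+1}-1)$ variables. If $N\geq 3$ and $A\seq\{1,\ldots,N\}$ contains only trivial solutions, then
\[
|A|\leq CN\exp\left(-c\left(\frac{\log N}{\log\log N}\right)^{\theta_k}\right),\qquad \theta_k=\frac{2^k-1}{3\cdot 2^k-2},
\]
where $C,c>0$ depend only on the equation.
\end{theorem}

Thus the exponent is $\frac14$ for $10$ variables and $\frac3{10}$ for $42$ variables, and it tends to $\frac13$. Bounds of this shape were first proved by Schoen and Shkredov \cite{SchShk}. Schoen and Sisask \cite{SS} reached the exponent $\frac15$ for $x+y+z=3w$, and longer equations are studied in \cite{Kos}. We know of no published exponent larger than $\frac15$. Behrend's construction \cite{Beh} shows that the exponent cannot exceed $\frac12$ for $x_1+\dots+x_{s-1}=(s-1)x_s$.

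\section{Preliminaries}

Throughout, $G$ is a finite abelian group and $\log$ is the natural logarithm. For $c\in\Z$ and $S\seq G$, we write $c\cdot S=\{cx:x\in S\}$. Inner products, convolutions and the norms $\|\cdot\|_q$ of functions on $G$ use counting measure, and $\hat f(\gamma)=\sum_xf(x)\overline{\gamma(x)}$. We set $\tilde f(x)=f(-x)$. For a random variable $Z$, we write $\|Z\|_{L^q}=(\E|Z|^q)^{1/q}$.

\subsection{Bohr sets and spectra}

If $B=\Bohr(\Gamma,\rho)$, let $B_\delta=\Bohr(\Gamma,\delta\rho)$. Note that $B_\delta+B_{\delta'}\seq B_{\delta+\delta'}$ and $c\cdot B_\delta\seq B_{|c|\delta}$. A Bohr set $B$ of rank $d\geq 1$ is \textbf{regular} if
\[
(1-12d|\delta|)|B|\leq |B_{1+\delta}|\leq(1+12d|\delta|)|B|\quad\text{whenever }|\delta|\leq 1/(12d).
\]
The following facts are standard (see \cite[Section 4]{SS} and \cite[Section 4.4]{TV}).

\begin{fact}\label{fact:bohr}
Let $B\seq G$ be a Bohr set of rank $d\geq 1$ and radius $\rho\leq 2$.
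\begin{enumerate}[$(a)$]
\item $|B|\geq(\rho/2\pi)^d|G|$, and $|B_{2\delta}|\leq 6^d|B_\delta|$ for all $\delta>0$.
\item $B_\delta$ is regular for some $\delta\in[\frac12,1]$.
\item If $G$ has prime order, then $B$ contains a proper generalized arithmetic progression of rank at most $d$ and size at least $(\rho/2\pi d)^d|G|$.
\end{enumerate}
\end{fact}

Given a nonempty set $T\seq G$, let $\Spec(T)=\{\gamma:|\widehat{\mu_T}(\gamma)|\geq\frac12\}$. We use Chang's Lemma \cite{Cha}, and its local form due to Sanders \cite{SanAS} (see \cite[Proposition 5.3]{SS}).

\begin{theorem}\label{thm:chang}
Fix $0<\eta\leq 1$.
\begin{enumerate}[$(a)$]
\item Suppose $T\seq G$ has size at least $e^{-D}|G|$, where $D\geq 1$. Then there is a Bohr set $B'$ of rank $O(D)$ and radius $\Omega(\eta/D)$ such that $|\gamma(t)-1|\leq\eta$ for all $t\in B'$ and $\gamma\in\Spec(T)$.
\item Suppose $S$ is a regular Bohr set of rank $d$ and radius $\rho$, and $T\seq S$ has size at least $e^{-D}|S|$, where $D\geq 1$. Then the same conclusion holds for some Bohr set $B'$ of rank $d+O(D)$ and radius $\Omega(\eta\rho/(d^2D))$.
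\end{enumerate}
\end{theorem}

The next lemma appears, for $\F_2^n$, in the proof of \cite[Lemma 9]{HKL}.

\begin{lemma}\label{lem:spec}
Suppose $\|\psi\|_2=1$, $T\seq G$ is nonempty, and $\|\tau_t\psi-\psi\|_2\leq\eta$ for all $t\in T-T$. If $t\in G$ satisfies $|\gamma(t)-1|\leq\eta$ for all $\gamma\in\Spec(T)$, then $\|\tau_t\psi-\psi\|_2\leq 2\eta$.
\end{lemma}
\begin{proof}
Let $P(\gamma)=|\hat\psi(\gamma)|^2/|G|$. This is a probability measure on the dual group, and $\|\tau_t\psi-\psi\|_2^2=\sum_\gamma P(\gamma)|\gamma(t)-1|^2$. Averaging over $t=u-u'$ with $u,u'\in T$ gives
\[
2\sum_\gamma P(\gamma)\big(1-|\widehat{\mu_T}(\gamma)|^2\big)\leq\eta^2.
\]
So the complement of $\Spec(T)$ has $P$-measure at most $\frac23\eta^2$. For $t$ as in the statement, it follows that $\|\tau_t\psi-\psi\|_2^2\leq\eta^2+\frac83\eta^2\leq 4\eta^2$.
\end{proof}

\subsection{Sampling}

The \textbf{empirical measure} of $(x_1,\ldots,x_n)\in G^n$ is $\frac1n\sum_i\delta_{x_i}$, where $\delta_x$ is the point mass at $x$. The following is a version of \cite[Lemma 10]{HKL} for moments.

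\begin{lemma}\label{lem:moment}
Let $A,A'\seq G$ be nonempty, and let $\nu,\nu'$ be the empirical measures of independent uniformly random tuples from $A^n$ and $(A')^{n'}$. Then for any $\phi\colon G\to[0,1]$, $x\in G$, and $q\geq 2$,
\[
\big\|(\nu-\mu_A)*(\nu'-\mu_{A'})*\phi\,(x)\big\|_{L^q}\leq 8q/\sqrt{nn'}.
\]
\end{lemma}
\begin{proof}
If $Z_1,\ldots,Z_n$ are independent and identically distributed with mean zero, then symmetrization, Khintchine's inequality, and the triangle inequality in $L^{q/2}$ give
\[
\textstyle\|\frac1n\sum_i Z_i\|_{L^q}\leq \frac2n\sqrt q\,\|(\sum_iZ_i^2)^{1/2}\|_{L^q}\leq 2\sqrt{q/n}\,\|Z_1\|_{L^q}.
\]
Apply this with the second tuple fixed, and then average over the second tuple. The norm in the statement is at most
\[
2\sqrt{q/n}\,\big\|(\delta_y-\mu_A)*(\nu'-\mu_{A'})*\phi\,(x)\big\|_{L^q},
\]
where $y\in A$ is uniform and independent of $\nu'$. For fixed $y$, the last random variable is an average of $n'$ independent mean zero terms, each at most $2$ in absolute value. A second application bounds its norm by $4\sqrt{q/n'}$.
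\end{proof}

\subsection{Exponential models}

The last tool is due to Lee \cite{Lee}, in the form given in \cite[Lemma 8]{HKL}. We need it with a general reference measure, so we include the proof.

\begin{lemma}\label{lem:lee}
Let $\mu$, $\nu$, and $w$ be probability measures on $G$, with $w>0$ and $\mu\leq Kw$. Fix $\lambda>0$. Then there is $g\colon G\to[0,1]$ such that the probability measure $\pi$ proportional to $w\exp(\lambda g*\tilde\nu)$ satisfies $\|\mu*\nu-\pi*\nu\|_1\leq 2\lambda^{-1}\log K$.
\end{lemma}
\begin{proof}
The functions $\lambda g*\tilde\nu$, for $g\colon G\to[0,1]$, form a compact convex set $\mathcal H$. Choose $h\in\mathcal H$ maximizing $\langle\mu,h\rangle-\log\langle w,e^h\rangle$, and let $\pi=we^h/\langle w,e^h\rangle$. For any $h'\in\mathcal H$, the derivative in the direction $h'-h$ is $\langle\mu-\pi,h'-h\rangle$, and it is not positive. Since relative entropy is nonnegative,
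\[
\langle\mu-\pi,h'\rangle\leq\langle\mu-\pi,h\rangle=\langle\mu-\pi,\log(\pi/w)\rangle\leq\langle\mu,\log(\mu/w)\rangle\leq\log K.
\]
Thus $\langle(\mu-\pi)*\nu,g'\rangle\leq\lambda^{-1}\log K$ for all $g'\colon G\to[0,1]$. The supremum of the left side is $\frac12\|(\mu-\pi)*\nu\|_1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first construct the estimator.

\begin{definition}\label{def:est}
Fix nonempty sets $A_1,A_2,A_3\seq G$ and an integer $r\geq 100$. Let $\mu_j=\mu_{A_j}$, $m=\lceil\log_2r\rceil$, and $r_i=\lceil 2^{-i/2}r\rceil$.
\begin{enumerate}
\item A \textbf{sample} $\omega$ is a family of tuples $\omega_{j,i}\in G^{r_i}$, called \textbf{batches}, where $0\leq i\leq m$ if $j\in\{1,2\}$, and $0\leq i<m$ if $j=3$. Let $\Omega$ be the set of samples such that $\omega_{j,i}\in A_j^{r_i}$ for all $j,i$.
\item The \textbf{speed} of $\omega_{j,i}$ is $2^i$ if $j\in\{1,2\}$, and $1-2^{i+1}$ if $j=3$. For $t\in G$, the sample $\omega+t$ is obtained by adding $ct$ to every entry of each batch of speed $c$. This defines an action of $G$ on samples.
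\item Given a sample $\omega$, let $\nu_{j,i}$ be the empirical measure of $\omega_{j,i}$, and set
\begin{align*}
\sigma_i&=\tfrac12(\nu_{1,i}*\mu_2+\mu_1*\nu_{2,i}),\\
\Phi_\omega&=\sigma_0*\mu_3+\sum_{i=0}^{m-1}2^{-i-1}\,(\sigma_{i+1}-\nu_{1,i}*\nu_{2,i})*\nu_{3,i}.
\end{align*}
\end{enumerate}
\end{definition}

The next lemma is the one new ingredient in the proof of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:tech}
In the setting of Definition \ref{def:est}, the following hold.
\begin{enumerate}[$(a)$]
\item A sample has at most $12r$ entries, and every speed has absolute value at most $2r$.
\item $\Phi_{\omega+t}=\tau_t\Phi_\omega$ for every sample $\omega$ and every $t\in G$.
\item If $\omega\in\Omega$ is uniformly random, then for any $g\colon G\to[0,1]$, $x\in G$, and $q\geq 2$,
\[
\big\|g*(\Phi_\omega-\mu_1*\mu_2*\mu_3)(x)\big\|_{L^q}\leq 80q/r.
\]
\end{enumerate}
\end{lemma}
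\begin{proof}
Part $(a)$. The number of entries is at most $3\sum_{i=0}^m(2^{-i/2}r+1)\leq 11r+3(m+1)\leq 12r$. The speeds are bounded by $2^m\leq 2r$.

Part $(b)$. Passing from $\omega$ to $\omega+t$ translates $\sigma_i$ by $2^it$. In particular, it translates $\sigma_0*\mu_3$ by $t$. It translates both $\sigma_{i+1}$ and $\nu_{1,i}*\nu_{2,i}$ by $2^{i+1}t$, and it translates $\nu_{3,i}$ by $(1-2^{i+1})t$. So every term of $\Phi_\omega$ is translated by $t$.

Part $(c)$. Set $\xi_{j,i}=\nu_{j,i}-\mu_j$ and
\[
e_i=\sigma_i-\mu_1*\mu_2=\tfrac12(\xi_{1,i}*\mu_2+\mu_1*\xi_{2,i}).
\]
Then $\nu_{1,i}*\nu_{2,i}=\mu_1*\mu_2+2e_i+\xi_{1,i}*\xi_{2,i}$. Therefore
\[
(\sigma_{i+1}-\nu_{1,i}*\nu_{2,i})*\nu_{3,i}=(e_{i+1}-2e_i)*\mu_3+Q_i,
\]
where
\[
Q_i=(e_{i+1}-2e_i)*\xi_{3,i}-\xi_{1,i}*\xi_{2,i}*\nu_{3,i}.
\]
The linear terms telescope, since $e_0+\sum_{i<m}2^{-i-1}(e_{i+1}-2e_i)=2^{-m}e_m$. So
\begin{equation*}
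\Phi_\omega-\mu_1*\mu_2*\mu_3=2^{-m}e_m*\mu_3+\sum_{i=0}^{m-1}2^{-i-1}Q_i.\tag{$\dagger$}
\end{equation*}

Since $e_m*\mu_3$ is a difference of probability measures, the first term on the right of $(\dagger)$ contributes at most $2^{-m}\leq 1/r$. After expanding $e_i$ and $e_{i+1}$, we see that $Q_i$ is a linear combination of five terms, with coefficients $\frac12,\frac12,-1,-1,-1$. Each term has the form $\xi*\xi'*\nu$. Here $\xi$ and $\xi'$ are the errors of two different batches, each of length at least $2^{-(i+1)/2}r$, and $\nu$ is a probability measure independent of those two batches. Condition on $\nu$ and apply Lemma \ref{lem:moment} with $\phi=g*\nu$. This gives $\|g*Q_i(x)\|_{L^q}\leq 32\cdot 2^{(i+1)/2}q/r$. By $(\dagger)$, the norm in $(c)$ is at most
\[
\frac1r+\frac{32q}{r}\sum_{i\geq 0}2^{-(i+1)/2}\leq\frac{80q}r.\qedhere
\]
\end{proof}

We now find a large stabilizer. The statement is arranged so that it also applies inside a Bohr set. For Theorem \ref{thm:main}, the reader may take $S=G$ and $w=\mu_G$.

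\begin{proposition}\label{prop:core}
There is an absolute constant $C$ for which the following holds. Fix $K\geq 2$ and $0<\epsilon\leq 1$, and set $M=C\epsilon^{-2}\log K$. Let $A_0,A_1,A_2,A_3,S\seq G$ be nonempty, and let $w>0$ be a probability measure on $G$. Assume:
\begin{enumerate}[$(i)$]
\item $|A_j+c\cdot S|\leq K|A_j|$ for $j\in\{1,2,3\}$ and all integers $|c|\leq M$;
\item $\mu_{A_0}\leq Kw$, and $w(x+t)\leq e^{\epsilon/160}w(x)$ for all $x\in G$ and $t\in S-S$.
\end{enumerate}
Then there is $T\seq S$, with $|T|\geq K^{-M}|S|$, such that $\Stab_\epsilon(\mu_{A_0}*\mu_{A_1}*\mu_{A_2}*\mu_{A_3})$ contains every $t\in G$ satisfying $|\gamma(t)-1|\leq\epsilon/8$ for all $\gamma\in\Spec(T)$.
\end{proposition}
\begin{proof}
Set $\lambda=8\epsilon^{-1}\log K$, $\delta=\epsilon/160$, and $r=\lceil 80\lambda/\delta\rceil$. Choose $C$ large enough that $M\geq 13r$. Let $\nu=\mu_{A_1}*\mu_{A_2}*\mu_{A_3}$. By Lemma \ref{lem:lee}, there is $g\colon G\to[0,1]$ such that, if $h=\lambda g*\tilde\nu$, $W=\langle w,e^h\rangle$, and $\pi=we^h/W$, then
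\begin{equation}\label{eq:model}
\|\mu_{A_0}*\nu-\pi*\nu\|_1\leq\epsilon/4.
\end{equation}
Apply Definition \ref{def:est} to $-A_1,-A_2,-A_3$ and $r$. Note that these sets also satisfy $(i)$. For a sample $\omega$, set $h_\omega=\lambda g*\Phi_\omega$, and define
\[
\psi=\sqrt\pi=(we^h/W)^{1/2}\quad\text{and}\quad\psi_\omega=(we^{h_\omega}/W)^{1/2}.
\]
Call $\omega\in\Omega$ \emph{good} if $\|\psi_\omega-\psi\|_2\leq 9\delta$.
\medskip

\noindent\emph{Claim 1:} At least half of the samples in $\Omega$ are good.

\noindent\emph{Proof:} Fix $x\in G$ and let $Z=h_\omega(x)-h(x)$, where $\omega\in\Omega$ is uniformly random. Lemma \ref{lem:tech}$(c)$ gives $\|Z\|_{L^q}\leq\delta q$ for all $q\geq 2$. So
\[
\|e^{Z/2}-1\|_{L^2}\leq\sum_{n\geq 1}\frac{\|Z\|_{L^{2n}}^n}{2^nn!}\leq\sum_{n\geq1}\frac{(\delta n)^n}{n!}\leq\sum_{n\geq 1}(e\delta)^n\leq 6\delta.
\]
Since $(\psi_\omega(x)-\psi(x))^2=\pi(x)(e^{Z/2}-1)^2$, summing over $x$ yields $\E\|\psi_\omega-\psi\|_2^2\leq 36\delta^2$. Now apply Markov's inequality.\claim
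\medskip

\noindent\emph{Claim 2:} If $t\in S-S$, and $\omega$ and $\omega+t$ are both good, then $\|\tau_t\psi-\psi\|_2\leq 20\delta$.

\noindent\emph{Proof:} By Lemma \ref{lem:tech}$(b)$ we have $h_{\omega+t}=\tau_th_\omega$, and so $\psi_{\omega+t}=(w/\tau_tw)^{1/2}\,\tau_t\psi_\omega$. Since $S-S$ is symmetric, $(ii)$ gives
\[
\|\psi_{\omega+t}-\tau_t\psi_\omega\|_2\leq(e^{\delta/2}-1)\|\psi_\omega\|_2\leq(e^{\delta/2}-1)(1+9\delta)\leq 2\delta.
\]
Also $\|\tau_t\psi-\tau_t\psi_\omega\|_2\leq 9\delta$ and $\|\psi_{\omega+t}-\psi\|_2\leq 9\delta$. The claim follows from the triangle inequality.\claim
\medskip

Consider the map $(\omega,u)\mapsto\omega+u$, defined on pairs with $\omega$ good and $u\in S$. If an entry of $\omega$ lies in $-A_j$ and has speed $c$, then the corresponding entry of $\omega+u$ lies in $-A_j+c\cdot S$. So the image has size at most $K^{12r}|\Omega|$, by $(i)$ and Lemma \ref{lem:tech}$(a)$. By Claim 1, some fiber has size at least $\frac12K^{-12r}|S|\geq K^{-M}|S|$. Within a fiber, $u$ determines $\omega$. Thus we can write this fiber as $\{(\omega_u,u):u\in T\}$, where $T\seq S$ and $|T|\geq K^{-M}|S|$. If $u,u'\in T$ then $\omega_{u'}=\omega_u+(u-u')$. So by Claim 2, $\|\tau_t\psi-\psi\|_2\leq 20\delta=\epsilon/8$ for all $t\in T-T$.

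Finally, suppose $|\gamma(t)-1|\leq\epsilon/8$ for all $\gamma\in\Spec(T)$. By Cauchy--Schwarz and Lemma \ref{lem:spec},
\[
\|\tau_t\pi-\pi\|_1\leq\|\tau_t\psi+\psi\|_2\|\tau_t\psi-\psi\|_2\leq\epsilon/2.
\]
Convolution with $\nu$ does not increase $\|\cdot\|_1$. So $t\in\Stab_\epsilon(\mu_{A_0}*\nu)$, by two applications of \eqref{eq:model}.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thm:stab}}}]
Apply Proposition \ref{prop:core} with $S=G$, $w=\mu_G$, and $K=2/\alpha$. Then apply Theorem \ref{thm:chang}$(a)$ to $T$, with $\eta=\epsilon/8$ and $D=O(\epsilon^{-2}\log^2K)$.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thm:main}}}]
Let $f=\mu_A*\mu_A*\mu_A*\mu_A$. By Theorem \ref{thm:stab}, $\Stab_1(f)$ contains a Bohr set of the required rank and radius. If $t\in\Stab_1(f)$, then $\sum_x\min\{f(x),\tau_tf(x)\}\geq\frac12$. So by Cauchy--Schwarz,
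\[
\langle f,\tau_tf\rangle\geq\sum_x\min\{f(x),\tau_tf(x)\}^2\geq\frac1{4|G|}.
\]
The number of representations of $t$ is $|A|^8\langle f,\tau_tf\rangle\geq\frac14\alpha^8|G|^7$.
\end{proof}

\begin{remark}
We add two comments on the scope of Theorem \ref{thm:stab}.
\begin{enumerate}[$(1)$]
\item By \cite[Theorem 4]{HKL}, the exponent $2$ cannot be lowered below $4/3$, and no fixed number of convolutions allows the exponent $1$. So the polynomial Bogolyubov conjecture cannot be proved by sharpening the bounds in Theorem \ref{thm:stab}.
\item Unlike the results of \cite{Con}, the theorem depends on commutativity. Let $H$ be the stabilizer of $1$ in the symmetric group $S_n$, with $n$ even, and let $A=\{g:g^{-1}(1)\leq n/2\}$. Both sets have density at least $1/n$, and $\mu_H*\mu_H*\mu_H*\mu_A=\mu_A$. But $|At\,\triangle\,A|\leq\frac12|A|$ only if $t$ maps at least three quarters of $\{1,\ldots,n/2\}$ into that set. Such $t$ have density $e^{-\Omega(n)}$.
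\end{enumerate}
\end{remark}

\section{Small doubling, Bohr sets, and invariant equations}

\subsection{Small doubling}

We use Ruzsa's modeling lemma \cite[Lemma 5.26]{TV}. It says that if $A\seq\Z$ is finite, $n\geq 2$, and $p>2n|nA-nA|$, then some $A'\seq A$ with $|A'|\geq|A|/n$ is Freiman isomorphic of order $n$ to a subset of $\Z/p\Z$.

\begin{proof}[\textnormal{\textbf{Proof of Corollary \ref{cor:Z}}}]
By the Pl\"unnecke--Ruzsa inequalities, $|16A-16A|\leq K^{32}|A|$. Choose a prime $p$ with $32K^{32}|A|<p\leq 128K^{32}|A|$. Then some $A'\seq A$ is Freiman isomorphic of order $16$ to a set $A''\seq\Z/p\Z$ of density $K^{-O(1)}$. By Theorem \ref{thm:main} and Fact \ref{fact:bohr}$(c)$, $4A''-4A''$ contains a proper progression of rank $O(\log^2K)$ and size at least $\exp(-O(\log^2K\log\log K))p$. The induced bijection between $4A''-4A''$ and $4A'-4A'$ is a Freiman isomorphism of order $2$. So it takes this progression to a proper progression of the same rank and size.
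\end{proof}

\subsection{Bohr sets}

In the following local form of Theorem \ref{thm:stab}, it is important that the radius shrinks only by a power of $d\log K$.

\begin{proposition}\label{prop:local}
Let $B\seq G$ be a regular Bohr set of rank $d\geq 1$ and radius $\rho\leq 2$. Suppose $K\geq 2$, and $A_0,A_1,A_2,A_3\seq B_{1+1/(24d)}$ each have size at least $|B|/K$. Then $\Stab_{1/10}(\mu_{A_0}*\mu_{A_1}*\mu_{A_2}*\mu_{A_3})$ contains a regular Bohr set of rank $d+O(\log^2K)$ and radius $\Omega(\rho/(d^4\log^3K))$.
\end{proposition}
\begin{proof}
Write $B=\Bohr(\Gamma,\rho)$ and $\|x\|=\rho^{-1}\max_{\gamma\in\Gamma}|\gamma(x)-1|$. The function $\|\cdot\|$ is symmetric and subadditive, and $B_\delta=\{x:\|x\|\leq\delta\}$. Define
\[
w_0(x)=\exp\big(-200d^2\max\{0,\|x\|-1-\tfrac1{24d}\}\big).
\]
We bound $\sum_xw_0(x)$ using regularity where $\|x\|\leq 1+\frac1{12d}$, and Fact \ref{fact:bohr}$(a)$ on the remaining dyadic ranges of $\|x\|$. This gives
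\[
\sum_xw_0(x)\leq|B|\Big(2+6^de^{-8d}+\sum_{i\geq 1}6^{(i+1)d}e^{-180d^2i}\Big)\leq 3|B|.
\]
Let $w$ be the probability measure proportional to $w_0$. Since $w_0=1$ on $A_0$, we have $\mu_{A_0}\leq 3Kw$.

We apply Proposition \ref{prop:core} with $\epsilon=\frac1{10}$ and with $3K$ in place of $K$, so that $M=O(\log K)$. By Fact \ref{fact:bohr}$(b)$, there is a regular Bohr set $S=B_\sigma$ with
\[
\sigma=\Omega(1/(d^2\log K)),\qquad M\sigma\leq 1/(24d),\qquad 400d^2\sigma\leq\epsilon/160.
\]
If $|c|\leq M$ then $A_j+c\cdot S\seq B_{1+1/(12d)}$, and this set has size at most $2|B|\leq 3K|A_j|$. So $(i)$ holds. If $t\in S-S$ then $\|t\|\leq 2\sigma$, and so $(ii)$ holds. We obtain $T\seq S$ of relative density $\exp(-O(\log^2K))$. Now apply Theorem \ref{thm:chang}$(b)$ with $\eta=\frac1{80}$, followed by Fact \ref{fact:bohr}$(b)$.
\end{proof}

\subsection{Invariant equations}

Fix $k\geq 1$ and an invariant equation $a_1x_1+\dots+a_sx_s=0$ with $s\geq\frac23(4^{k+1}-1)$. In this subsection, implied constants may depend on the equation (and hence on $k$). Let $G=\Z/p\Z$, where $p>\sum_i|a_i|$ is prime. A dilate of a Bohr set by a nonzero element of $G$ is again a Bohr set, with the same rank and radius, and dilation preserves regularity.

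We use the density increment method in Bohr sets, as in \cite{Bou,SchShk,SS}. Used directly, Proposition \ref{prop:local} spends rank $\log^2(2/\alpha)$ to gain a constant factor in density. We do better by applying it to iterated sumsets. If a sumset is sparse then the gain is large, and if it is dense then the next application is cheap. Iterated sumsets are used for a related purpose in \cite{Kos}.

\begin{lemma}\label{lem:inc}
Let $B\seq G$ be a regular Bohr set of rank $d\geq 1$ and radius $\rho\leq 2$. Suppose $A\seq B$ has size $\alpha|B|>0$ and contains only trivial solutions. Fix $L\geq\log(4/\alpha)$ and set $R=2L^{2^k/(2^k-1)}$. Then one of the following holds.
\begin{enumerate}[$(i)$]
\item $|B_\delta|\leq 2/\alpha$ for some $\delta=\Omega(d^{-k-1})$ with $\delta\leq 1$.
\item There are $u=\Omega(1)$, $x\in G$, and a regular Bohr set $B'$ of rank $d+O(Ru)$ and radius $\Omega(\rho/(dL)^{O(1)})$, such that $|A\cap(x+B')|\geq e^u\alpha|B'|$.
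\end{enumerate}
\end{lemma}
\begin{proof}
Arrange $\frac23(4^{k+1}-1)$ of the indices $1,\ldots,s$ as the vertices of two rooted trees of height $k$, in which every non-leaf has four children. We may assume $1$ and $2$ are leaves. Let $\ell(i)$ be the height of $i$ above the leaves, so that the roots have $\ell(i)=k$. Call the remaining indices \emph{spare}, and set $\ell(i)=0$ for these.

Set $a=a_1\cdots a_s$, $b_i=a/a_i$, and $\eta=1/(40s)$. By Fact \ref{fact:bohr}$(b)$, there are regular Bohr sets $B^{(\ell)}=B_{\delta_\ell}$, for $0\leq\ell\leq k$, such that
\[
\delta_k\leq\frac{\eta}{12d|a|},\qquad\delta_{\ell-1}\leq\frac{\delta_\ell}{100sd},\qquad\delta_0=\Omega(d^{-k-1}).
\]
For $1\leq i\leq s$, let $f_i(x)$ be the density of $A$ in $x+b_i\cdot B^{(\ell(i))}$. If $f_i(x)\geq(1+\eta)\alpha$ for some $i$ and $x$, then $(ii)$ holds with $u=\log(1+\eta)$. So assume this does not happen. Each $f_i$ sums to $|A|$ and is supported on $B_{1+\eta/(12d)}$, which has size at most $(1+\eta)|B|$. So there is $x$ with $\sum_if_i(x)\geq(1-\eta)s\alpha$. It follows that $f_i(x)\geq(1-2s\eta)\alpha=0.95\alpha$ for all $i$. Thus the sets
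\[
X_i=\{y\in B^{(\ell(i))}:x+b_iy\in A\}
\]
satisfy $|X_i|\geq 0.95\alpha|B^{(\ell(i))}|$.

If $|X_1|\leq 1$ or $|X_2|\leq 1$, then $(i)$ holds with $\delta=\delta_0$. Otherwise we can shrink $X_1$ and $X_2$, keeping at least a third of each, so that $b_1\cdot X_1$ and $b_2\cdot X_2$ are disjoint. (If these sets share at least two elements, divide the shared elements as evenly as possible. If they share one, delete it from the first set.) Now
\begin{equation*}
0\notin X_1+\dots+X_s.\tag{$\ddagger$}
\end{equation*}
Indeed, if $y_i\in X_i$ and $\sum_iy_i=0$, then the elements $x_i=x+b_iy_i$ of $A$ satisfy $\sum_ia_ix_i=a\sum_iy_i=0$, while $x_1\neq x_2$.

For a vertex $i$ of either tree, let $Y_i$ be the sum of the sets $X_j$, where $j$ ranges over $i$ and its descendants. Then $Y_i\seq B^{(\ell(i))}_{1+1/(100d)}$. Set
\[
D_i=\log\big(|B^{(\ell(i))}|/|Y_i|\big).
\]
Since $|Y_i|\geq|X_i|\geq\frac14\alpha|B^{(\ell(i))}|$, we have $D_i\leq L$.
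\medskip

\noindent\emph{Claim:} There is a non-leaf $i$ such that $D_i\geq\frac12$, and $D_j\leq\sqrt{RD_i}$ for every child $j$ of $i$.

\noindent\emph{Proof:} Let $i$ and $i'$ be the roots. Choose an element of $X_j$ for each spare index $j$, and let $y$ be their sum. By $(\ddagger)$, $Y_i$ and $-y-Y_{i'}$ are disjoint. Both lie in $B^{(k)}_{1+1/(100d)}$, which has size at most $1.12|B^{(k)}|$. So one of the roots has $D_i\geq\log(1/0.56)\geq\frac12$.

Suppose the claim fails. Then each non-leaf $i$ with $D_i\geq\frac12$ has a child $j$ with $D_j/R>(D_i/R)^{1/2}$. Since $R\geq 2$, this child has $D_j\geq\frac12$ as well. Starting from the root found above, after $k$ steps we reach a leaf $j$ with
\[
D_j>R\,(2R)^{-2^{-k}}=2^{1-2^{1-k}}L\geq L.
\]
This is a contradiction.\claim
\medskip

Fix $i$ as in the claim, and let $K=\exp(\sqrt{RD_i})$. Then $1\leq\log K\leq 2L^{3/2}$. Let $f$ be the convolution of the four measures $\mu_{Y_j}$, where $j$ is a child of $i$. Apply Proposition \ref{prop:local} to these four sets and $B^{(\ell(i)-1)}$. We obtain a regular Bohr set $B''\seq\Stab_{1/10}(f)$ of rank $d+O(RD_i)$ and radius $\Omega(\rho/(dL)^{O(1)})$. In particular, $\|f*\mu_{B''}-f\|_1\leq\frac1{10}$.

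The probability measure $\mu_{X_i}*f$ is supported on $Y_i$. So $\mu_{X_i}*f*\mu_{B''}$ gives $Y_i$ measure at least $0.95$, and hence
\[
\|\mu_{X_i}*\mu_{B''}\|_\infty\geq\|\mu_{X_i}*f*\mu_{B''}\|_\infty\geq 0.95/|Y_i|.
\]
Since $i$ is not a leaf, $X_i$ was not shrunk. So the density of $X_i$ in some translate of $B''$ is at least
\[
0.95|X_i|/|Y_i|\geq 0.9\,\alpha e^{D_i}\geq\alpha e^{D_i/2},
\]
where the last inequality uses $D_i\geq\frac12$. Therefore $(ii)$ holds with $B'=b_i\cdot B''$ and $u=D_i/2$.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thm:roth}}}]
We may assume $A\neq\emptyset$. Choose a prime $p$ with $N\sum_i|a_i|<p\leq 2N\sum_i|a_i|$. Then $A$ contains only trivial solutions when viewed as a subset of $G=\Z/p\Z$. Set $L=\log(4p/|A|)$ and $R=2L^{2^k/(2^k-1)}$.

Start with $B=G$, which is a regular Bohr set of rank $1$ and radius $2$ (defined by the trivial character). Apply Lemma \ref{lem:inc} repeatedly with this fixed $L$. Whenever $(ii)$ holds, replace $B$ by $B'$ and $A$ by $(A-x)\cap B'$. The new set contains only trivial solutions, because the equation is invariant.

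Densities are at most $1$, so the values of $u$ sum to at most $L$. Thus $(i)$ holds after $O(L)$ steps, and the rank is $d=O(RL)=O(L^3)$ throughout. The final radius is therefore at least $\exp(-O(L\log 2L))$. By $(i)$ and Fact \ref{fact:bohr}$(a)$,
\[
\exp(-O(RL^2\log 2L))\,p\leq|B_\delta|\leq e^L.
\]
Since $RL^2=2L^{1/\theta_k}$, we conclude that $\log N=O(L^{1/\theta_k}\log 2L)$. So
\[
L=\Omega\big((\log N/\log\log N)^{\theta_k}\big).
\]
The theorem follows, since $|A|=4pe^{-L}$ and $p=O(N)$.
\end{proof}

\end{document}
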